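\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[a4paper,margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand\E{\mathbb E}
\newcommand\Z{\mathbb Z}
\newcommand\Hex{\mathbb H}
\newcommand\G{\mathcal G}
\newcommand\eps{\varepsilon}
\newcommand\Var{\operatorname{Var}}
\newcommand\dist{\operatorname{dist}}
\newcommand\CR{\operatorname{CR}}
\newcommand\CLE{\mathrm{CLE}_4}
\newcommand\SLE{\mathrm{SLE}_4}

\title[Level lines in 2D]{Conformal invariance of level lines in 2D:\\ the loop $\mathrm O(2)$ model and Lipschitz functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the loop $\mathrm O(2)$ model on the hexagonal lattice converges to the nested conformal loop ensemble $\CLE$ for every edge weight $x\in[1/\sqrt2,1]$. Under two-arc boundary conditions, the interface converges to $\SLE$. At $x=1$ this answers a question of Schramm on uniform Lipschitz functions.

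We also show that the height function converges to $\sqrt{2/\pi}$ times the Gaussian free field in arbitrary simply connected domains, and that its variance at distance $n$ from the boundary is asymptotic to $\pi^{-2}\log n$. Neither constant depends on $x$.

Our starting point is a recent theorem giving convergence of the field, with an unidentified constant, in smooth domains. The new ingredients are a crossing estimate along rough boundaries and a proof that the limiting field is insensitive to microscopic boundary data.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Preface}
The loop $\mathrm O(2)$ model describes the level lines of a random integer-valued Lipschitz function on the triangular lattice. Glazman and Lammers~\cite{GL} proved that, for edge weights $x\in[1/\sqrt2,1]$, loops appear at all scales and the variance of the height is of logarithmic order. A recent preprint of OpenAI~\cite{OA1} shows that, in the same range and in smooth domains, the height function converges to a multiple $\sigma(x)$ of the Gaussian free field (GFF).

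That work does not determine $\sigma(x)$ and makes no claim about the loops. Convergence of averaged heights does not by itself control level lines, which depend on microscopic connections. Moreover, the domains cut out by level lines are fractal, so a theorem for smooth domains does not apply to them. The purpose of this article is to overcome these two obstacles.

\subsection{Informal statement of the main results}
All results hold for each fixed $x\in[1/\sqrt2,1]$.

\subsubsection{Convergence of the level lines}
The loops converge, as curves, to nested $\CLE$ (Theorem~\ref{thm:cle}). The interface created by two boundary arcs converges to $\SLE$ (Theorem~\ref{thm:sle}). This confirms the predicted scaling limit~\cite[Section~5.6]{KN} on the whole interval where delocalisation is known, including the conjectured critical point. The case $x=1$ of Theorem~\ref{thm:sle} is the interface part of~\cite[Problem~2.2]{Sch}.

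\subsubsection{The exact constant}
We prove that $\sigma(x)=\sqrt{2/\pi}$, and that the field converges with no regularity assumption on the domain (Theorem~\ref{thm:gff}). The two-sided logarithmic bounds of~\cite{GL} become an asymptotic formula (Theorem~\ref{thm:var}).

\subsubsection{What remains open}
Localisation for all $x<1/\sqrt2$, predicted by Nienhuis~\cite{Nie}, is not proved here. Nor do we treat $x>1$, where the correlation inequalities that we use are unavailable.

\subsection{Proof strategy}

\subsubsection{Crossings along rough boundaries}
Exploring a level line leaves a flat boundary. For $x>1/\sqrt2$ this boundary condition is not extremal for the spin FKG inequality, so the usual comparison of domains fails. We instead compute the mean height near the boundary in two ways. The comparison shows that, with probability at least $1/4$, a path of the boundary's spin leaves the boundary and surrounds a given nearby point. Crossing estimates in arbitrary quads follow.

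\subsubsection{Insensitivity to microscopic data}
By reflection positivity, the field tested against a Laplacian is asymptotically independent of everything in a disjoint half-plane. We upgrade the half-plane to the exterior of a small triangle. To do so we condition on typical spins along its three sides, open gaps at its corners, and move the sides apart by analytic continuation. The resulting statement is local, and so holds in any domain.

\subsubsection{Identification of the limit}
The mean height is now a harmonic martingale observable, which gives $\SLE$. Comparing variances before and after revealing the interface gives $\sigma(x)$. Finally, the outermost loops converge to a two-valued local set of the GFF, which is $\CLE$.

\subsection{Background}
Macroscopic loops were obtained at $x=1/\sqrt2$ in~\cite{DGPS}, at $x=1$ in~\cite{GM}, and in between in~\cite{GL}; see also~\cite{GHZ}. The closest earlier results are~\cite{OA1} and its companion~\cite{OA2}, which treats the field with two boundary arcs at $x=1$. We use the main theorem of the preprint~\cite{OA1} as a black box, and only for discs.

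Several ideas are borrowed. The spin representation comes from~\cite{GM,GL}. Analytic continuation in the position of an observable was used for the six-vertex model in~\cite{DKLM}. The works~\cite{OA1,OA2} apply it to pinned pieces of a smooth boundary separated by gaps, and derive attachment to that boundary from a comparison of means. We adapt both ideas to rough boundaries and to random data. The identification of discrete loops through two-valued sets was carried out for the random-cluster model with $q=4$ in~\cite{ADHLM}, where the boundary conditions are extremal.

\subsection{Organisation of the paper}
Section~\ref{sec:results} states the results. Section~\ref{sec:spins} contains mixing estimates and Section~\ref{sec:cross} crossing estimates. Section~\ref{sec:field} treats the field in rough domains, and Section~\ref{sec:lines} proves the four theorems.

\section{Definitions and formal statements}\label{sec:results}

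\subsection{The model}
Let $\delta\Hex$ be the hexagonal lattice of mesh $\delta$. Its faces are called \emph{sites}; they form a triangular lattice. A \emph{lattice domain} is a bounded simply connected open set $\Omega$ whose boundary is a subgraph of $\delta\Hex$. Slits are allowed. A \emph{boundary site} is a site of $\Omega$ with an edge on $\partial\Omega$.

Fix $x\in[1/\sqrt2,1]$. We consider integer-valued functions $h$ on the sites of $\Omega$, with prescribed values at the boundary sites, that differ by at most one at neighbours. The probability of $h$ is proportional to $x^{N(h)}$, where $N(h)$ counts the pairs of neighbours with different values. We view $h$ as a function on $\Omega$ and write $h(g)=\int hg$. The edges separating different values form disjoint \emph{level lines}.

The \emph{flat law} has boundary value $0$. Its level lines are loops and follow the loop $\mathrm O(2)$ model, with weight $2^{\#\text{loops}}x^{\#\text{edges}}$. Given the loops, the jumps of $h$ across them are independent fair signs. Hence
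\begin{equation}\label{eq:cov}
\E[h(z)h(w)]=\E[N_{zw}],\qquad N_{zw}:=\#\{\text{loops surrounding $z$ and $w$}\}.
\end{equation}
The \emph{two-arc law} has boundary values $0$ and $-1$ on two complementary arcs. One level line $\gamma$, the \emph{interface}, then joins the two marked points. Given $\gamma$, the law is flat on each side, up to a shift. Given an initial segment of $\gamma$, it is a two-arc law in the slit domain.

Let $\Gamma_D$ be the GFF in $D$, with covariance $G_D=(-\Delta_D)^{-1}$, and set $\lambda=\sqrt{\pi/8}$. We rely on the following result.

\begin{theorem*}[{\cite[Theorem~1.2]{OA1}}]
There is $\sigma=\sigma(x)\in(0,\infty)$ with the following property. Let $D$ be a bounded $C^2$ Jordan domain. Let $\Omega_\delta\subset D$ exhaust its compact subsets and be bounded by simple cycles converging uniformly to $\partial D$. Under the flat law, $h$ converges in law to $\sigma\Gamma_D$ as a random distribution.
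\end{theorem*}

\subsection{Main results}
Curves are compared in the uniform distance, up to reparametrisation. Two collections of loops are \emph{$\eps$-close} if some partial matching covers all loops of diameter above $\eps$ and pairs only loops within distance $\eps$. In the first two theorems, $D$ is a Jordan domain and $\Omega_\delta$ is bounded by a simple cycle converging uniformly to $\partial D$.

\begin{theorem}[Convergence of the loops]\label{thm:cle}
For every $x\in[1/\sqrt2,1]$, the loop $\mathrm O(2)$ model in $\Omega_\delta$ converges in law to nested $\CLE$ in $D$.
\end{theorem}

\begin{theorem}[Convergence of the interface]\label{thm:sle}
Let $x\in[1/\sqrt2,1]$ and suppose that the marked points converge to distinct points $a,b\in\partial D$. Then $\gamma$ converges in law to chordal $\SLE$ in $(D,a,b)$.
\end{theorem}

\begin{theorem}[Convergence of the field]\label{thm:gff}
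For every $x\in[1/\sqrt2,1]$ we have $\sigma(x)=\sqrt{2/\pi}$. Let lattice domains $\Omega_\delta$ converge in the Carath\'eodory sense to a simply connected domain $D\neq\mathbb C$. Under the flat law, $h$ converges to $\sqrt{2/\pi}\,\Gamma_D$, jointly on test functions in $C_c^\infty(D)$. Under the two-arc law, with marked points converging to distinct prime ends, it converges to $m+\sqrt{2/\pi}\,\Gamma_D$. Here $m$ is the bounded harmonic function with boundary values $0$ and $-1$ on the two arcs.
\end{theorem}

\begin{theorem}[Sharp delocalisation]\label{thm:var}
Let $x\in[1/\sqrt2,1]$ and $\delta=1$. Under the flat law, uniformly in $\Omega$ and $u$,
\[
\Var[h(u)]=\E[N_{uu}]=\Big(\frac1{\pi^2}+o(1)\Big)\log\dist(u,\partial\Omega)\qquad\text{as }\dist(u,\partial\Omega)\to\infty.
\]
\end{theorem}

Below, $c,C>0$ may depend on $x$ and on fixed macroscopic shapes, but not on $\delta$.

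\section{Spin representation and mixing}\label{sec:spins}

\subsection{Spins and cells}
Define the \emph{black spin} $B$ to be $+$ when $h\in\{0,1\}+4\Z$, and the \emph{white spin} $W$ to be $+$ when $h\in\{0,-1\}+4\Z$. Both are $-$ otherwise. For neighbours $u,v$,
\begin{equation}\label{eq:incr}
h(v)-h(u)=\tfrac12(W_uB_v-B_uW_v).
\end{equation}
On a connected set where one spin is constant, $h$ takes at most two consecutive values. A level line is \emph{black} if $B$ changes across it, and \emph{white} otherwise. Thus $W$ is constant along a black line, and $\gamma$ is black.

As $\Omega$ exhausts the plane, the flat law of the spins converges to a measure $\mu$~\cite[Section~3]{GL}. It is invariant under lattice symmetries and under exchanging the colours. Flat and two-arc laws are obtained from $\mu$ by fixing the spins at the boundary sites.

A \emph{cell} is an upward triangle of three neighbouring sites. It is \emph{closed} if $B$ is not constant on it, and \emph{open} if $W$ is not constant on it. Each remaining cell is open independently with probability $x^2$, and closed otherwise. An open cell is \emph{plus} or \emph{minus} according to $B$. Cells sharing a site are adjacent, so the cells form a triangular lattice. Given $B$ and the statuses of the cells, $W$ assigns independent fair signs to the clusters of sites joined by closed cells.

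A \emph{history} prescribes $B$ at finitely many sites, and the statuses of some cells all of whose sites are prescribed. Statuses are ordered by minus $<$ closed $<$ plus. An \emph{admissible law} is $\mu$ conditioned on a history and on equalities $W_u=W_v$ along finitely many edges. The sites, cells and edges involved are its \emph{obstacles}. Flat and two-arc laws are admissible, up to a global flip of $W$.

We use the following known properties.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} Under an admissible law, $B$ and the statuses are positively associated. Admissible laws with the same equalities and ordered histories are stochastically ordered.
\item\label{P2} Suppose that a circuit of cells is plus (or minus) and is crossed by no equality. Then its two sides are independent, and the law on each side does not depend on the obstacles on the other.
\item\label{P3} Fix a polygonal curve and a neighbourhood of it in which all obstacles are plus sites or plus cells. With probability at least $c$, the neighbourhood contains a path of plus cells following the curve; this is a circuit if the curve is closed. The constant is scale invariant. Hence an annulus of radii $r<R$ with only such obstacles contains a plus circuit with probability at least $1-C(r/R)^c$. The same holds for minus.
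\item\label{P4} The law of $h$ in a finite set is stochastically increasing in its boundary values.
\end{enumerate}
Properties \ref{P1} and \ref{P2} are proved in~\cite[Section~2]{OA1}, extending~\cite[Section~3]{GL}. Property \ref{P3} is the circuit estimate of~\cite[Appendix~A]{GL}, glued along the curve using \ref{P1} and \ref{P2}. Property \ref{P4} holds because the potential is convex for $x\le1$. All of these also hold with the colours exchanged.

\begin{lemma}[Coupling]\label{lem:couple}
Let $\nu\le\nu'$ be admissible laws with the same equalities, whose ordered histories differ only in a set $\Sigma$. They can be coupled to agree beyond the first circuit, seen from $\Sigma$, that separates $\Sigma$ from a given region, is crossed by no equality, and is plus for $\nu$. The same holds with ``minus for $\nu'$''.
\end{lemma}
\begin{proof}
Starting from $\Sigma$, reveal cells and their sites one at a time in both configurations. Keep them ordered using \ref{P1}, and do not explore past cells that are plus for $\nu$. The circuit found is plus in both configurations, so \ref{P2} applies. The second statement is symmetric.
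\end{proof}

\subsection{Mixing for one colour}

\begin{lemma}\label{lem:black}
Fix an annulus. Let $\beta$ be a history in its hole, and let $\nu$ be an admissible law whose obstacles lie outside its outer boundary. Then $c\,\mu(\beta)\le\nu(\beta)\le C\mu(\beta)$.
\end{lemma}
\begin{proof}
Split the annulus into two rings. For a circuit $\zeta$ in the outer ring, let $\zeta^+$ be the event that it is plus. By \ref{P3}, such a circuit exists with probability at least $c$, both under $\nu$ and under $\nu(\cdot\,|\,\beta)$. Decomposing over the outermost one shows that $\nu(\beta)$ is comparable to an average of the numbers $\mu(\beta\,|\,\zeta^+)$. It therefore suffices to show that $\mu(\zeta^+|\,\beta)$ is comparable for all $\beta$.

Let $\beta^+$ be the all-plus history in the hole. By \ref{P1}, $\mu(\zeta^+|\,\beta)\le\mu(\zeta^+|\,\beta^+)$. Conversely, given $\beta$, the inner ring contains a plus circuit with probability at least $c$. Outside the innermost one, the law dominates $\mu(\cdot\,|\,\beta^+)$. Thus $\mu(\zeta^+|\,\beta)\ge c\,\mu(\zeta^+|\,\beta^+)$.
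\end{proof}

\begin{lemma}\label{lem:clusters}
Fix a rectangle $R$ and a neighbourhood of it. The number of open or closed clusters of $R$ that cross it from bottom to top is tight, uniformly over admissible laws with no obstacle in that neighbourhood.
\end{lemma}
\begin{proof}
Open and closed crossing clusters alternate, so by symmetry it suffices to count plus clusters. Reveal the leftmost and rightmost plus crossings and everything on their outer sides. Let $V$ be the region between them. We claim that they are joined by a plus path with conditional probability at least $c$.

By \ref{P1}, we may impose outside $V$ the minimal history that keeps both crossings plus. All cells bordering $V$ are then open, except for boundedly many at its four corners. Now raise the history behind the two crossings to plus, along the middle of $R$. This affects $V$ only through the closed connections between the corner cells, so it changes probabilities by a bounded factor. The claim follows from \ref{P3}.

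If the two crossings are not joined, replace the left one by the leftmost plus crossing to the right of its cluster, and repeat. The number of plus clusters thus has a geometric tail.
\end{proof}

\subsection{Mixing for both colours}
Property \ref{P1} does not allow us to condition on white spins. The next lemma uses the monotonicity of the heights in its place.

\begin{lemma}\label{lem:mix}
Fix an annulus $A$, a neighbourhood of it, and $\eps>0$. There exist $M<\infty$ and an event $\G$, depending on the spins in $A$, with the following properties.
\begin{enumerate}
\item $\nu(\G)\ge1-\eps$ for every admissible $\nu$ with no obstacle in the neighbourhood.
\item $\mu(E\cap E'\cap\G)\le M\mu(E)\mu(E')$ for all events $E$ and $E'$ depending on the spins and statuses in the hole and outside $A$, respectively.
\end{enumerate}
\end{lemma}
\begin{proof}
Divide $A$ into rings $A_1,\dots,A_6$, from the inside out. Let $a$ be the minimum, over circuits in $A_1$ around the hole, of the maximal height on the circuit. Let $\G$ be the event that $A_2$ and $A_6$ both contain such a circuit on which $|h-a|\le k$.

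\emph{The first property.} By planar duality, a rectangle with $K$ vertical crossing clusters is crossed horizontally by a path of cells made of $O(K+1)$ open or closed pieces. One spin is constant on each piece, so $h$ varies by $O(K+1)$ along the path. Use finitely many rectangles to build circuits in $A_1$, $A_2$ and $A_6$, together with a radial path crossing $A$. Every circuit in $A_1$ meets the radial path, so $a$ is within the range of $h$ on this network. Lemma~\ref{lem:clusters} gives the first property for large $k$.

\emph{Finding two black loops.} On $\G$, reveal the heights inside the innermost valid circuit of $A_2$ and outside the outermost valid circuit of $A_6$. We claim that, with conditional probability at least $c_k$, both $A_3$ and $A_5$ contain a circuit with $h\le a-k-2$.

By \ref{P4}, it suffices to prove this for boundary values in $\{a+k,a+k+1\}$. We produce such boundary values as follows. Condition $\mu$ on all sites and cells being plus, on and beyond the two circuits. The heights on each circuit then lie in a pair $\{j,j+1\}$, which we call its level. Condition further on the two levels being equal, and shift the heights.

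Before this last conditioning, the following holds with probability bounded below, by \ref{P3} and Lemma~\ref{lem:clusters}. The two circuits are joined by plus paths to plus circuits in $A_3$ and $A_5$, respectively. Between these plus circuits, each of $A_3$ and $A_5$ contains $k+3$ open circuits of alternating signs. Finally, the number of closed clusters surrounding the hole between the two circuits is bounded.

By \eqref{eq:incr}, successive surrounding open clusters have the same level if their signs agree. Otherwise their levels differ by $\pm2$, according to the white spin of the closed cluster between them. These white spins are independent and fair, and the number of steps is even and bounded. With probability bounded below, the first half of the steps go down and the second half go up. The two levels are then equal and the low circuits exist. This proves the claim.

A low circuit is separated from a valid circuit by level lines at two consecutive levels, and one of them is black. Let $\mathcal L$ be the event that $A_2\cup A_3$ and $A_5\cup A_6$ both contain a black loop around the hole. We have shown that $\mu(E\cap E'\cap\G)\le c_k^{-1}\mu(E\cap E'\cap\mathcal L)$.

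\emph{Factorisation.} Decompose $\mathcal L$ over the innermost and the outermost of these loops, and over the spins along them. Given these data, the inside and the outside are independent. By Lemma~\ref{lem:black}, applied in $A_4$, the probability that two given loops are present with given spins is at most $4C$ times the product of the two probabilities. The factor $4$ accounts for the two white spins. Summing gives the second property.
\end{proof}

In particular, for flat and two-arc laws $\nu$ and events $E$ in a fixed disc inside the domain,
\begin{equation}\label{eq:contig}
\mu(E)\to0\quad\Longrightarrow\quad\nu(E)\to0\qquad\text{as }\delta\to0.
\end{equation}
The same holds for any fixed Jordan subdomain in place of the disc.

\section{Crossing estimates up to the boundary}\label{sec:cross}

\subsection{Crossings between walls}
A \emph{plus wall} of an admissible law is a path in $\delta\Hex$ such that, on the sites along one of its sides, $B$ is prescribed to be $+$ and $W$ is forced to be constant. Examples are a flat boundary and the plus side of a revealed black line.

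A \emph{quad} is a simply connected domain whose boundary is divided into two \emph{sides} and two \emph{ends}. Its \emph{modulus} is the extremal distance between the ends. A quad \emph{lies between plus walls} if its sides run along plus walls, with the prescribed sites facing inwards, and it meets no other obstacle.

\begin{proposition}\label{prop:rsw}
For every $m_0>0$ there is $c>0$ such that the following holds. In a quad $Q$ of modulus at least $m_0$ lying between plus walls, the two sides are joined by a path with $B=+$ with probability at least $c$.
\end{proposition}

\begin{proof}
We may assume that the modulus is $m_0$. Map $Q$ conformally onto a rectangle, let $o$ be the preimage of its centre, and set $\rho=\dist(o,\partial Q)$. We use two standard facts~\cite[Chapter~4]{Pom}. Connected subsets of $Q$ of diameter at most $c_1\rho$ have small conformal image. Also, the middle of each side is reached from $o$ by a hyperbolic ray of Euclidean length at most $C\rho$. If $\rho/\delta$ is bounded, the proposition follows from the second fact and the finite energy of $B$. We assume from now on that $\rho/\delta$ is large.

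\emph{Step 1: a pocket.} Fix a side and a large constant $L$. By Koebe's theorem, the distance to $\partial Q$ along the ray is comparable to its speed. Hence the ray contains a point $z$, conformally close to the side and at hyperbolic distance at most $C(L)$ from $o$, with
\[
d:=\dist(z,\partial Q)\le c_1\rho/(2L).
\]
By the first fact, an arc $\kappa$ of the circle of radius $c_1\rho/2$ about $z$ separates $z$ from $o$ and has both endpoints on the chosen side. It cuts off a \emph{pocket} containing $z$, bounded by $\kappa$ and the wall.

Let $\mathcal A$ be the event that the plus cluster of the wall within the pocket contains $z$ or separates it from $\kappa$. We show that $\mathcal A$ has probability at least $1/4$. By \ref{P1}, we may prescribe $B=-$ at the sites meeting $\kappa$ that are not on the wall. Call the resulting law $\nu'$. Flipping $W$ if necessary, we have $h=0$ on the wall and $h\in\{-2,-1\}$ on the newly prescribed sites.

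\emph{Step 2: an upper bound on the mean.} Reveal the level lines at height $-1/2$ that start on the boundary of the pocket. If $z$ lies on their upper side, then $\mathcal A$ occurs, and $z$ is in a flat domain at height $0$. Otherwise $z$ is in a region with boundary values at most $-1$, so its conditional mean is at most $-1$ by \ref{P4}. Therefore
\begin{equation}\label{eq:upper}
\E_{\nu'}[h(z)]\le-1+\nu'(\mathcal A).
\end{equation}

\emph{Step 3: a lower bound on the mean.} Let $\nu''$ be $\mu$ conditioned only on the following: $W=+$ on the wall of the pocket, $B=-$ at all sites meeting $\kappa$, and $W=-$ at those of them that are not on the wall. Under $\nu''$, the heights lie in $\{-1,0\}$ on the wall and equal $-2$ on the rest of $\kappa$. By \ref{P4}, $\E_{\nu'}[h(z)]\ge\E_{\nu''}[h(z)]$.

We study $\nu''$ with the colours exchanged, so that closed cells now force $B$ to be constant. Let $\mathcal C$ be the closed cluster of $\kappa$. Flipping $B$ outside $\mathcal C$ preserves $\nu''$; let $h'$ be the resulting height function. On $\mathcal C$ we have $h=h'\in\{-2,-1\}$. By \eqref{eq:incr}, the average $(h+h')/2$ is constant on each component of the complement of $\mathcal C$. It equals $-1/2$ or $-5/2$ there, because $W$ does not change across the edges leaving $\mathcal C$.

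Within distance $Ld$ of $z$, the only obstacles of $\nu''$ are sites with $W=+$. By \ref{P3}, for $L$ large, an open circuit surrounds the disc of radius $2d$ about $z$, within that distance, with probability at least $7/8$. Its interior is disjoint from $\mathcal C$ and contains a site of the wall. At that site $\{h,h'\}=\{-1,0\}$. Hence $(h+h')(z)/2=-1/2$ on this event, and
\[
\E_{\nu''}[h(z)]\ge-\tfrac12-2\cdot\tfrac18=-\tfrac34.
\]
With \eqref{eq:upper}, this gives $\nu'(\mathcal A)\ge1/4$.

\emph{Step 4: gluing.} Let $z_1,z_2$ be the points constructed for the two sides. They are joined through $o$ by a bounded chain of discs, each of radius comparable to its distance from $\partial Q$. By \ref{P3}, with probability at least $c$ there is a connected plus set in $Q$ that contains small circuits around $z_1$ and $z_2$ and leaves both pockets. On the two events $\mathcal A$, this set meets the plus clusters of both walls. All three events are increasing, so \ref{P1} concludes the proof.
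\end{proof}

\begin{corollary}\label{cor:quad}
A quad of modulus $M$ lying between plus walls, or between minus walls, is crossed from end to end by a black line with probability at most $Ce^{-cM}$.
\end{corollary}
\begin{proof}
A plus path joining the sides blocks black lines. Sites not adjacent to a wall have bounded conformal diameter. We may therefore choose order $M$ subquads of unit modulus with no such site in common, and apply Proposition~\ref{prop:rsw} to them successively.
\end{proof}

\subsection{Counting level lines}
A \emph{strand} of a rectangle is a piece of a level line crossing it from bottom to top.

\begin{lemma}\label{lem:strands}
The number of black strands of a rectangle free of obstacles has an exponential tail, with constants depending only on the aspect ratio.
\end{lemma}
\begin{proof}
Reveal the rightmost black strand, and then the others one by one from the left. At every second step, the unexplored region is a quad between walls of the same sign, and its modulus is bounded below. By Proposition~\ref{prop:rsw}, it contains no further strand with probability at least $c$.
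\end{proof}

The flat law is symmetric in the two colours, so bounds on black loops also apply to white loops. Let $\rho_\Omega$ denote the hyperbolic distance in $\Omega$.

\begin{lemma}\label{lem:cov}
Under the flat law, $\E[N_{zw}]\le\Psi(\rho_\Omega(z,w))$, where $\Psi(t):=Ce^{-ct}\log(2+1/t)$.
\end{lemma}
\begin{proof}
Let $t=\rho_\Omega(z,w)$. For $t\ge t_0$, the points are separated by a quad of modulus at least $ct$ with both sides on $\partial\Omega$. Each black loop surrounding both points crosses it twice. Reveal the crossings in order. After an even number of them, the remaining quad lies between plus walls and has a larger modulus. By Corollary~\ref{cor:quad}, there are $k$ such loops with probability at most $(Ce^{-ct})^k$.

For $t<t_0$, choose $w'$ with $\rho_\Omega(z,w')=t_0$. A loop surrounding $z$ and $w$ either surrounds $w'$ or meets the geodesic from $z$ to $w'$. If it meets the geodesic at distance $s$ from $z$, its diameter is at least $\max(s,|z-w|)$. It therefore crosses one of $O(\log(2+1/t))$ fixed rectangles of bounded aspect ratio in $\Omega$. Lemma~\ref{lem:strands} concludes the proof.
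\end{proof}

The function $\Psi$ is decreasing, and hyperbolic distances increase in subdomains. By \eqref{eq:cov}, the lemma thus also bounds the conditional covariance of $h$ given the interface or the outermost loops.

\section{The field in rough domains}\label{sec:field}

For $f,g\in C_c^\infty(\mathbb C)$, set
\[
\varkappa(f,g):=\exp\big(-\sigma^2\textstyle\int fg-\tfrac12\sigma^2\int|\nabla f|^2\big).
\]
Fix a closed upward triangle $T$ with sides along the three lattice directions. Let $f$ and $g$ be supported in its interior, with $\int g=0$, and define
\[
Y:=e^{ih(g-\Delta f)}-\varkappa(f,g)\,e^{ih(g)}.
\]
This is a bounded function of the spins in $T$. We show that it has asymptotically zero mean given the spins outside $T$.

\subsection{Moving the three sides}
Remove from each side of $T$ its points within distance $\eps$ of a corner. Let $S_1,S_2,S_3$ be the $\eps/100$-neighbourhoods of the three remaining segments. We take $\eps$ small compared with the distance from $\partial T$ to the supports of $f$ and $g$.

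\begin{lemma}\label{lem:move}
As $\delta\to0$, we have $\mu(YF_1F_2F_3)\to0$, uniformly over functions $F_j$ of the spins in $S_j$ with $|F_j|\le1$.
\end{lemma}
\begin{proof}
\emph{One half-plane.} By Lemma~\ref{lem:couple} and \ref{P3}, the flat law in a disc of radius $R$ agrees with $\mu$ on a fixed disc up to probability $CR^{-c}$. The theorem of~\cite{OA1} thus shows that, under $\mu$, the field converges to $\sigma$ times the full-plane GFF on test functions of zero integral. A Gaussian computation then gives $\mu(Ye^{ih(g')})\to0$ whenever $\int g'=0$ and $g'$ vanishes on the support of $f$.

The measure $\mu$ is reflection positive in every row of sites, in each of the three directions. Indeed, flat laws in symmetric hexagons are Markov across the axis. Let $\theta$ be the reflection in a horizontal row below the support of $Y$, and let $F$ be a function of the spins below that row with $|F|\le1$. By Cauchy--Schwarz,
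\begin{equation}\label{eq:half}
|\mu(YF)|^2\le\mu(Y\,\theta\overline Y)\longrightarrow0.
\end{equation}

\emph{Analytic continuation.} Let $U$ and $V$ be bounded functions on opposite sides of a row, at a positive distance from it. Let $n$ be the unit normal pointing towards $V$, and let $V_t$ be the translate of $V$ by $tn$, rounded to an even number of rows. Translation by two rows is a self-adjoint contraction for the reflection inner product. It is positive, by reflection positivity in the intermediate row. The spectral theorem gives, for some $t_0>0$,
\[
\mu(UV_t)=\int_{[0,\infty]}e^{-(t+t_0)s}\,d\pi_\delta(s),\qquad\|\pi_\delta\|\le\|U\|_\infty\|V\|_\infty.
\]
These functions of $t$ are analytic and uniformly bounded on $\{\operatorname{Re}t>-t_0\}$. By Vitali's theorem, if $\mu(UV_t)\to0$ for all large $t$, then $\mu(UV)\to0$.

\emph{The four moves.} Label the sides so that their outward normals have arguments $270^\circ$, $30^\circ$ and $150^\circ$. Translate $F_2$ far in direction $30^\circ$, and then much farther in direction $330^\circ$. Next translate $F_3$ far in direction $150^\circ$, and then much farther in direction $210^\circ$.

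At the start of each move, the moving function is separated from all other factors by a row normal to the direction of motion. For the first and third moves this follows from the gaps at the corners. For the second and fourth it holds because the direction turns by only $60^\circ$. The displaced $F_2$ is no obstruction to the last two moves, since its displacements have negative inner product with both directions.

At the end, all three functions lie below the support of $Y$, so \eqref{eq:half} applies. Undoing the moves one at a time by analytic continuation proves the lemma.
\end{proof}

\subsection{Closing the corners}

\begin{proposition}\label{prop:null}
Let $T'$ be any neighbourhood of $T$. As $\delta\to0$, we have $\mu(YF)\to0$, uniformly over functions $F$ of the spins outside $T'$ with $|F|\le1$.
\end{proposition}
\begin{proof}
Round $T$ to a lattice triangle. Consider the cells outside $T$ that contain a site of $\partial T$. Let $\nu_0$ be $\mu$ conditioned on the statuses of these cells and on $B$ at their sites. This is a random admissible law whose average is $\mu$. Fix $\eps_2>0$ such that the discs of radius $\eps_2$ about the corners avoid the supports of $Y$ and $F$. Let $\eps\ll\eps_1\ll\eps_2$.

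\emph{Step 1: making the corners minus.} Set $B=-$ at the prescribed sites within distance $\eps_1$ of a corner. Give each affected cell the lowest status compatible with its spins. Call the resulting law $\nu_1$; it satisfies $\nu_1\le\nu_0$.

By Lemma~\ref{lem:couple}, the two laws agree outside the $\eps_2$-discs as soon as the sample of $\nu_0$ has a minus circuit around each corner between radii $2\eps_1$ and $\eps_2$. Averaging over $\nu_0$ and applying \ref{P3} to $\mu$, we get
\[
\E\,|\nu_0(YF)-\nu_1(YF)|\le C(\eps_1/\eps_2)^c.
\]

Let $w$ be the restriction of $W$ to the sites of $\partial T$ at distance at least $\eps_1/2$ from the corners. Under $\nu_1$, the outer cells at all other sites of $\partial T$ are open. Given $w$, the inside and the outside of $T$ are therefore independent. Hence $\nu_1(YF)=\nu_1(Y\psi(w))$ for some function $\psi$ with $|\psi|\le1$.

\emph{Step 2: opening gaps.} Erase the history within distance $\eps$ of the corners, and call the resulting law $\nu_2$. Then $\nu_1$ is $\nu_2$ conditioned on the erased sites and cells being minus. Within distance $\eps_1/4$ of a corner, all obstacles of $\nu_2$ are minus. Lemma~\ref{lem:couple} and \ref{P3} give
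\[
|\nu_1(Y\psi)-\nu_2(Y\psi)|\le C(\eps/\eps_1)^c.
\]

\emph{Step 3: separating the sides.} We have $\nu_2=\mu(\cdot\,|\,H_1\cap H_2\cap H_3)$, where $H_j$ is a history along the $j$th side. Write $w=(w_1,w_2,w_3)$ accordingly. Fix $\eta>0$. Apply Lemma~\ref{lem:mix}, with error $\eta$, to an annulus in $S_j$ surrounding $H_j$. This gives events $\G_j$ and a constant $M$. Define
\[
F_j^{w_j}:=\frac{\mu(H_j,w_j,\G_j\mid\text{spins on and outside the boundary of }S_j)}{\mu(H_j,w_j)}.
\]
By the Markov property this is a function of the spins on the boundary of $S_j$. It is bounded by $M$. The three regions are conditionally independent, so
\[
\nu_2(Y\psi\,1_{\G_1\cap\G_2\cap\G_3})=\sum_w\psi(w)\,\frac{\prod_j\mu(H_j,w_j)}{\mu(H_1\cap H_2\cap H_3)}\;\mu\Big(Y\prod_jF_j^{w_j}\Big).
\]
By Lemma~\ref{lem:black}, the fractions sum to at most $C(\eps)$. By Lemma~\ref{lem:move}, the right side therefore tends to zero, uniformly in the histories and in $\psi$. Removing the indicator costs at most $C\eta$.

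It remains to let $\delta$, $\eta$, $\eps$ and $\eps_1$ tend to zero, in this order.
\end{proof}

\subsection{Convergence of the field}
A sequence of lattice domains may have several Carath\'eodory limits, depending on the base point. We call them \emph{kernels}.

\begin{proposition}\label{prop:field}
Let $O_1,\dots,O_k\ne\mathbb C$ be distinct kernels of $(\Omega_\delta)$. Under the flat law, the restrictions of $h$ converge jointly to independent fields $\sigma\Gamma_{O_1},\dots,\sigma\Gamma_{O_k}$. In the two-arc setting of Theorem~\ref{thm:gff}, $h$ converges to $m+\sigma\Gamma_D$, and $\E[h(g)]\to\int mg$ for all $g\in C_c^\infty(D)$.
\end{proposition}
\begin{proof}
Let $O$ be the union of the kernels and let $\nu$ be the law of $h$. We claim that, for all $f,g\in C_c^\infty(O)$,
\begin{equation}\label{eq:cm}
\nu\big(e^{ih(g-\Delta f)}\big)=\varkappa(f,g)\,\nu\big(e^{ih(g)}\big)+o(1).
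\end{equation}
If this holds for $f_1$ and $f_2$ and all $g$, then it holds for $f_1+f_2$. By a partition of unity, we may assume that $f$ is supported in the interior of a triangle $T\subset O$.

Write $g=g_0+g_1+g_2$ with the following properties. The function $g_0$ is supported inside $T$ and has zero integral. The function $g_1$ vanishes on a neighbourhood $T'$ of $T$. The function $g_2$ is supported near $\partial T$, has zero integral, and has arbitrarily small logarithmic energy. Such a decomposition is obtained by cutting $g$ in a thin layer around $\partial T$, and carrying the excess mass across one side by a thin double layer.

By \eqref{eq:contig}, $h(g_2)$ is small in probability. Define $Y$ using $f$ and $g_0$. Proposition~\ref{prop:null} says that the conditional mean of $Y$, given the spins outside $T'$, tends to zero in $\mu$-probability. This conditional mean depends only on the spins along $\partial T'$, and it is the same function under $\nu$. By \eqref{eq:contig} it also tends to zero in $\nu$-probability. Hence $\nu(Ye^{ih(g_1)})\to0$, which proves \eqref{eq:cm}.

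We now push $g$ to the boundary. Map each kernel conformally onto the unit disc, and let $O(r)$ be the union of the preimages of the disc of radius $r$. Let $f_n$ be a smooth average of $G_{O(r)}g$ over $r\in[1-2/n,1-1/n]$, and set $g_n=g+\Delta f_n$. In conformal coordinates, $g_n$ is supported at these radii, and the angular density of $|g_n|$ is bounded uniformly in $n$. Applying \eqref{eq:cm} with $f=-f_n$ gives
\[
\nu\big(e^{ih(g)}\big)=\varkappa(-f_n,g)^{-1}\,\nu\big(e^{ih(g_n)}\big)+o(1),\qquad\varkappa(-f_n,g)\xrightarrow[n\to\infty]{}e^{\sigma^2G_O(g,g)/2}.
\]
It remains to find the limit of $h(g_n)$ as $\delta\to0$ and then $n\to\infty$.

In the flat case, Lemma~\ref{lem:cov} bounds the second moment in each kernel by $\iint|g_n||g_n|\Psi(\rho_O)$. This tends to zero.

In the two-arc case, the same bound applies to the conditional variance given $\gamma$. The conditional mean is $0$ on one side of $\gamma$ and $-1$ on the other. A point conformally close to one arc, and away from the marked points, is separated from the other arc by a quad of large modulus. By Corollary~\ref{cor:quad}, it lies on the side of the nearby arc with probability close to one. Thus $h(g_n)-\int mg_n\to0$ in probability, and $\int mg_n=\int mg$ because $m$ is harmonic. The means converge because $h(g)$ is bounded in $L^2$.
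\end{proof}

\section{Convergence of the level lines}\label{sec:lines}

\subsection{Proof of Theorem~\ref{thm:sle}}
We use the theorem of Kemppainen and Smirnov~\cite{KS}. Its hypothesis (Condition~C2) is the following, for some $M$. At any stopping time, a quad of modulus at least $M$ in the slit domain, with both sides on the same one of the two arcs, is subsequently crossed with probability at most $1/2$. Its conclusion is that the conformal images of the curves in the disc are tight. Moreover, along subsequences, the curves and their driving functions converge jointly to a Loewner curve and its driving function, and the latter has all moments.

The hypothesis holds by Corollary~\ref{cor:quad} and the Markov property. Consider a subsequential limit, mapped to the upper half-plane, with Loewner maps $g_t$ and driving function $U_t$. For a test function $g$, the process $\E[h(g)\mid\gamma[0,t]]$ is a martingale. The convergence of means in Proposition~\ref{prop:field} is uniform over Carath\'eodory-compact families of marked domains. It follows that $\arg(g_t(z)-U_t)$ is a martingale until the hull approaches $z$.

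As $z\to\infty$,
\[
\log(g_t(z)-U_t)=\log z-\frac{U_t}{z}+\frac{4t-U_t^2}{2z^2}+O(|z|^{-3}).
\]
Hence $U_t$ and $U_t^2-4t$ are martingales, and the limit is $\SLE$ by L\'evy's characterisation. By Rad\'o's theorem~\cite[Chapter~2]{Pom}, the conformal maps onto $\Omega_\delta$ converge uniformly on the closed disc. The curves therefore converge in the original coordinates. \qed

\subsection{Proof of Theorem~\ref{thm:gff}}
By Proposition~\ref{prop:field}, it only remains to find $\sigma$. Take the two-arc law in a disc $D$, and a joint subsequential limit of $\gamma$ and $h$. The limiting curve, still denoted by $\gamma$, is an $\SLE$. Let $D^-$ be its side adjacent to the arc of height $-1$.

Apply Proposition~\ref{prop:field} to the flat laws on the two sides. By Lemma~\ref{lem:cov}, the contribution of a thin neighbourhood of $\gamma$ is small in $L^2$. Thus, given $\gamma$, the limiting field is $-1_{D^-}+\sigma\Gamma_{D\setminus\gamma}$. Unconditionally it is $m+\sigma\Gamma_D$. Comparing variances gives
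\[
\sigma^2\big(G_D(g,g)-\E[G_{D\setminus\gamma}(g,g)]\big)=\Var\Big[\int_{D^-}g\Big].
\]
Schramm and Sheffield~\cite{SS} couple $\SLE$ with a GFF whose boundary values jump by $2\lambda$. Given the curve, the field is a GFF with constant boundary values on each side, and the two constants differ by $2\lambda$. This yields the same identity with $\sigma^2$ replaced by $(2\lambda)^{-2}$. The right side is positive for $g\ge0$, $g\neq0$. Hence $\sigma=1/(2\lambda)=\sqrt{2/\pi}$. \qed

\subsection{The outermost loops}
A random closed set $A$ is a \emph{thin local set of $\Gamma_D$ with labels $\pm2\lambda$} if the following holds. Given $A$ and the labels, $\Gamma_D$ is the sum, over the components $O$ of $D\setminus A$, of independent GFFs in $O$ and of the functions $\pm2\lambda1_O$.

By~\cite[Propositions~1 and~2]{ASW}, there is a unique such set with $A\cup\partial D$ connected. It is the carpet of a $\CLE$, and the labels are independent fair signs given $A$. The components $O$ are Jordan domains whose closures are disjoint and contained in $D$, and they are locally finite.

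Let $A_\delta$ be the set of points of $\Omega_\delta$ that are not strictly inside a loop.

\begin{proposition}\label{prop:carpet}
Let $\Omega_\delta$ converge to $D\neq\mathbb C$ in the Carath\'eodory sense. In conformal coordinates, $A_\delta$ converges in law to the $\CLE$ carpet $A$ in the Hausdorff distance. In any coupling realising this convergence, each component of $D\setminus A$ is a kernel of the interiors of outermost loops. Distinct components come from distinct loops.
\end{proposition}
\begin{proof}
Take a joint subsequential limit of $A_\delta$, of $h$, and of the signs of the outermost loops around the rational points. Include the indicators that two rational points have the same outermost loop. The limiting set $A$ is connected to $\partial D$. Each component $O$ of $D\setminus A$ is a kernel of loop interiors and carries a sign $\epsilon_O$.

A plus circuit and a minus circuit around a disc force a loop around it. By \ref{P3}, a fixed point is almost surely not in $A$, so $A$ has zero area.

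Given the outermost loops and their signs, the laws inside the loops are independent and flat, and $h=0$ on $A_\delta$. Split a test function into a part compactly supported in finitely many components and a remainder supported on a set of small area. Proposition~\ref{prop:field} applies to the first part, even if several components come from the same loop. By Lemma~\ref{lem:cov}, the remainder is small in $L^2$. The limiting field is therefore
\[
\sum_O\big(\epsilon_O1_O+\sigma\Gamma_O\big),
\]
with conditionally independent GFFs. By Proposition~\ref{prop:field} it is also $\sigma\Gamma_D$. Since $1/\sigma=2\lambda$, the set $A$ is the $\CLE$ carpet.

Finally, the discrete signs are independent given the loops. So $\E[\epsilon_O\epsilon_{O'}\mid A]$ is the conditional probability that $O$ and $O'$ come from the same loop. It vanishes for $O\ne O'$ because the labels are independent.
\end{proof}

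\subsection{Proof of Theorem~\ref{thm:cle}}
It remains to exclude thin parts of loops, which Proposition~\ref{prop:carpet} does not detect.

\emph{Step 1: tightness in the bulk.} Apply Lemma~\ref{lem:strands} successively at well-separated scales. An annulus of radii $r<R$ inside $D$ is then crossed $k$ times with probability at most $C_k(r/R)^{\lambda_k}$, where $\lambda_k\to\infty$. By the criterion of Aizenman and Burchard~\cite{AB}, loops contained in a compact subset of $D$ are tight as curves. Moreover, the number of loops of diameter at least $\eta$ meeting a given compact set is tight.

\emph{Step 2: no large loop stays near the boundary.} Work in conformal coordinates. Suppose that a black loop of diameter at least $\eta$ stays within distance $\eps$ of the boundary. It then runs along one of $O(1/\eta)$ fixed boundary arcs of length $c\eta$. Along such an arc, place order $\eta/\eps$ disjoint half-annuli of inner radius $2\eps$ and fixed modulus. A plus path joining the two sides of any one of them blocks the loop. By Proposition~\ref{prop:rsw}, the probability of such a loop tends to zero with $\eps$, uniformly in small $\delta$.

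\emph{Step 3: strands have room on both sides.} Fix a rectangle $R$, well inside $D$, and $d$ much smaller than its height $s$. Reveal its black strands from the left up to the $j$th one, $\alpha$. Let $z$ be the rightmost point, on the horizontal line through the centre of $R$, at distance $d$ from $\alpha$.

On the right of $\alpha$, the annulus of radii $2d$ and $s/4$ about $z$ contains a quad that separates $z$ from the far right. This quad has both sides on $\alpha$ and modulus at least $c\log(s/d)$. By the proof of Corollary~\ref{cor:quad}, with probability at least $1-C(d/s)^c$ its sides are joined by a path with the same spin as the right side of $\alpha$. This path and $\alpha$ enclose a region containing the disc of radius $d/2$ about $z$. No black line reaching the top or bottom line of $R$ can enter this region.

The same holds on the left of $\alpha$, for white strands, and for all rational rectangles in both orientations. The number of strands is tight. We may therefore pass to a subsequence and a coupling in which every strand has such a region on each side, containing a disc whose radius does not tend to zero.

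\emph{Step 4: the trace.} Consider outermost loops $\ell_\delta$ whose diameters do not tend to zero, and a Hausdorff limit $\ell$. By Step~2, $\ell$ meets $D$. Near any point of $\ell\cap D$, the loop $\ell_\delta$ has strands in arbitrarily small rectangles. By Step~3, there are discs inside $\ell_\delta$ arbitrarily close to that point.

These discs lie in components of $D\setminus A$. By Proposition~\ref{prop:carpet}, they all lie in the same component $O$. Since $\ell\cap D\subset A$, we get $\ell\cap D\subset\partial O$. The set $\ell$ is connected and $\partial O$ is a compact subset of $D$, so $\ell\subset\partial O$. By Step~1, along a subsequence $\ell_\delta$ converges to a closed curve in $\partial O$, which winds once around $O$.

\emph{Step 5: no backtracking.} Suppose that this curve does not traverse $\partial O$ monotonically. Then some arc of $\partial O$ is traversed twice. Choose a subarc $I$ and a horizontal or vertical strip that $I$ crosses, meeting its boundary only at the endpoints. The loop $\ell_\delta$ has two disjoint pieces $\alpha,\alpha'$ that converge to $I$ and cross the strip, up to an error tending to zero.

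Apply Step~3 in a narrower strip, on the side of $\alpha$ facing $\alpha'$. It gives a disc of fixed radius that is disjoint from $\ell_\delta$ and lies between $\alpha$ and $\alpha'$. Join the ends of $\alpha$ and $\alpha'$ by short segments. The resulting closed curve winds around the disc, but converges to a closed curve contained in the simple arc $I$. This is a contradiction.

Thus each macroscopic outermost loop converges to a loop of $\CLE$. By Proposition~\ref{prop:carpet}, each loop of $\CLE$ arises from exactly one of them.

\emph{Step 6: nesting.} Inside each outermost loop the law is flat, and the loop converges uniformly to a Jordan curve. By induction, the first $n$ generations converge for every $n$. By Step~1, the number of loops of diameter at least $\eta$ is tight, and so is their depth of nesting. \qed

\subsection{Proof of Theorem~\ref{thm:var}}
Let $\Omega_0=\Omega$, and let $\Omega_k$ be the interior of the $k$th loop around $u$, counted from the outside. Write $\CR_k$ for the conformal radius of $\Omega_k$ seen from $u$. If there is no $k$th loop, set $\CR_k=1$. Define $T_k=\log\CR_{k-1}-\log\CR_k$.

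Given $\Omega_{k-1}$, the law inside it is flat. Rescale it to have conformal radius one, and apply Proposition~\ref{prop:carpet} with Carath\'eodory compactness. As $\CR_{k-1}\to\infty$, the conditional law of $T_k$ converges to the corresponding law for $\CLE$, uniformly in the domain. By~\cite{SSW}, this is the exit time of a standard Brownian motion from $(-\pi,\pi)$, whose mean is $\pi^2$.

By \ref{P3}, the variables $T_k$ have uniformly exponential tails. Hence, for every $\eps>0$, there is $R_0$ such that
\[
\big|\E[T_k\mid\Omega_{k-1}]-\pi^2\big|\le\eps\qquad\text{whenever }\CR_{k-1}>R_0.
\]
Let $\tau$ be the first $k$ with $\CR_k\le R_0$. Then $T_1+\dots+T_\tau=\log\CR_0+O(\log R_0)$. By optional stopping,
\[
\frac{\log\CR_0}{\pi^2+\eps}-C(R_0)\le\E[\tau]\le\frac{\log\CR_0}{\pi^2-\eps}+C(R_0).
\]
The number of further loops around $u$ is at most $CR_0$, by Koebe's theorem. The same theorem shows that $\CR_0$ is comparable to $\dist(u,\partial\Omega)$. The result follows from \eqref{eq:cov}. \qed

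\end{document}
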